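\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\ff}{\mathbf f}
\newcommand{\one}{\mathbf 1}
\newcommand{\CF}{CF^\bullet}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Unobstructed Tropical Lagrangians in Every Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

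\begin{abstract}
To every closed subscheme $Y$ of the Novikov torus we attach an unobstructed immersed Lagrangian in $(\CC^*)^n$ which lies over a small neighborhood of the tropicalization of $Y$, and whose Floer-theoretic support is exactly $Y$. It is embedded for hypersurfaces without self-intersections and, more generally, for primitive complete intersections. We also show that a spin Lagrangian lift of a smooth tropical curve, of any genus, is unobstructed if and only if the curve is realizable.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Tropical Lagrangians and Mirror Symmetry}
Let $\Lambda$ be the Novikov field over $\CC$. The symplectic manifold $X=(\CC^*)^n$ and the analytic torus $(\Lambda^*)^n$ both fiber over $Q=\RR^n$, by the moment map $\pi$ and by the valuation. They are mirror in the sense of \cite{SYZ}: a point $z\in(\Lambda^*)^n$ corresponds to a brane $F_z$, the fiber of $\pi$ over $\val(z)$ with a unitary local system. One expects a subvariety $Y$ to correspond to a Lagrangian lying close to $\pi^{-1}(\Trop Y)$. Such \emph{tropical Lagrangians} were built for curves and hypersurfaces by Matessi, Mikhalkin, Mak--Ruddat and Hicks \cite{Ma,Mi,MR,H1}; see \cite{Ha} for curves with four-valent vertices. They are rarely exact, and their Floer cohomology is defined only after one finds a bounding cochain.

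Hicks \cite{H1} proved that the lift $L(\phi)$ of a tropical hypersurface without self-intersections has a bounding cochain. Assuming a suitable Fukaya--Seidel category, he showed that it is mirror to \emph{some} divisor in the expected linear system. He conjectured that every divisor with tropicalization $\phi$ can be obtained \cite[Conjecture 5.3]{H1}. In \cite{H2} he supplied the non-compact pearly model used in \cite{H1}, and proved that lifts of smooth curves of genus zero are unobstructed. Rigid curves in tropical abelian threefolds are treated in \cite{H3}.

In higher codimension there are tropical varieties which are not tropicalizations \cite{Sp}. Hicks conjectured that the lift of a tropical curve is unobstructed exactly when the curve is realizable \cite[\S1.1]{H2}. He derived realizability from unobstructedness under an assumption on family Floer theory. To our knowledge the opposite implication has remained open.

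\subsection{Summary of Results}
Section \ref{sec:background} fixes notation. In Section \ref{sec:construction} we associate a Lagrangian $L(\ff)$ to any list $\ff=(f_1,\dots,f_k)$ of Laurent polynomials. The locus $\ff=0$ is the preimage of a product of hyperplanes under a monomial map. Accordingly, we define $L(\ff)$ as the image of a product of \emph{exact} pairs of pants under a linear Lagrangian correspondence. For $k=1$ this recovers $L(\phi)$. In Section \ref{sec:unobstructed} a method of Fukaya \cite{F2} turns this description into a bounding cochain. The outcome is the following.

\begin{mainthm}\label{thm:A}
Let $\emptyset\neq Y\subsetneq(\Lambda^*)^n$ be a closed subscheme and let $\epsilon>0$. There is an immersed Lagrangian brane $L\subset X$ with a bounding cochain $b$ such that $\pi(L)$ is $\epsilon$-close to $\Trop Y$ in the Hausdorff metric, and
\[
HF^\bullet((L,b),F_z)\neq0\quad\Longleftrightarrow\quad z\in Y .
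\]
If $Y$ is a primitive complete intersection (Definition \ref{def:primitive}), then $L$ can be taken to be embedded.
\end{mainthm}

Hypersurfaces without self-intersections are the primitive complete intersections of codimension one. Immersions cannot be avoided in general (Example \ref{exam:immersed}). The statement about the support follows from a finer computation, made in Section \ref{sec:mirror}. Let $\cO_q$ be the ring of analytic functions on $\val^{-1}(q)$.

\begin{mainthm}\label{thm:B}
There are a local system and a bounding cochain $b$ on $L(\ff)$ such that, for every $q\in Q$, the family Floer complex $\CF((L(\ff),b),F_q;\cO_q)$ is homotopy equivalent to the Koszul complex of $f_1,\dots,f_k$ over $\cO_q$.
\end{mainthm}

For $k=1$ this prescribes the mirror divisor itself. It proves \cite[Conjecture 5.3]{H1} at the level of Floer complexes with torus fibers. In Section \ref{sec:curves} we turn to the embedded lifts of curves, which need not be complete intersections, and prove the conjecture of \cite[\S1.1]{H2} for smooth curves (see Theorem \ref{thm:curves}).

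\begin{mainthm}\label{thm:C}
Let $V\subset\RR^n$ be a smooth tropical curve, and let $L_V$ be a sufficiently thin standard lift of $V$. Suppose that $L_V$ is spin. Then $L_V$ carries a unitary local system with a bounding cochain if and only if $V$ is realizable.
\end{mainthm}

The spin condition is part of the definition of a lift in \cite{H2}, and is automatic for $n\le3$. Three algebraic lemmas are collected in Appendix \ref{app}.

We use the de Rham model of Floer theory, where \cite{H1,H2} use the pearly model. Its published construction concerns closed Lagrangians, and Subsection \ref{subsec:model} adapts it to our non-compact ones. There we rely on the steps of that construction as well as on its statements. We do not construct a Fukaya--Seidel category, so we say nothing about the boundary of a toric compactification. Nor do we produce embedded lifts for varieties which are neither curves nor complete intersections.

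\section{Background: Tropical Geometry and Lagrangian Correspondences}
\label{sec:background}
\subsection{Tropical Geometry}
Write $\Lambda_0$, $\Lambda_+$ and $U_\Lambda$ for the elements of $\Lambda$ of non-negative, positive and zero valuation. For a compact polytope $\Pi\subset Q$ with rational slopes, $\cO(\Pi)$ is the ring of Laurent series converging on $\val^{-1}(\Pi)$, with
\[
\val\Big(\sum c_vz^v\Big)=\min_{v,\ q\in\Pi}(\val c_v+v\cdot q).
\]
Thus $\cO_q=\cO(\{q\})$.

Let $f_j=\sum_{v\in A_j}c_{jv}z^v$, for $1\le j\le k$, be Laurent polynomials with $c_{jv}\ne0$ and $|A_j|\geq2$. Define affine maps
\[
\iota_j:Q\to\RR^{A_j},\qquad \iota_j(q)_v=\val c_{jv}+v\cdot q .
\]
The tropicalization of $f_j$ is $\phi_j(q)=\min_v\iota_j(q)_v$, and $V(\phi_j)$ is the locus where this minimum is attained at least twice. Put $Z(\ff)=\bigcap_jV(\phi_j)$. Every ideal of Laurent polynomials has a finite generating set $\ff$ for which $Z(\ff)$ is the set $\Trop Y=\val(Y)$ of valuations of its zeros \cite[\S\S2.6, 3.2]{MS}. Such a set is a \emph{tropical basis}.

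\begin{definition}\label{def:primitive}
For $q\in Q$, let $\Delta_j(q)$ be the convex hull of the exponents attaining $\phi_j(q)$. Let $M_j(q)$ be the lattice of integer vectors parallel to $\Delta_j(q)$. We call $\ff$, or its zero scheme, a \emph{primitive complete intersection} if for every $q\in Z(\ff)$:
\begin{itemize}
\item the only lattice points of each $\Delta_j(q)$ are its vertices;
\item the sum $M_1(q)+\dots+M_k(q)$ is direct and is saturated in $\ZZ^n$.
\end{itemize}
\end{definition}

In this case $Z(\ff)$ has codimension $k$. Tropical intersections of the expected dimension lift \cite{OP}, so $\ff$ is a tropical basis.

\begin{lemma}\label{lemma:hoffman}
There is a constant $C$ such that the following holds for all small $\delta$. If $q\in Q$, and $A_j'\subset A_j$ are sets with $\iota_j(q)_v\le\phi_j(q)+\delta$ for all $v\in A'_j$, then there is $q'$ with $|q-q'|\le C\delta$ and $\iota_j(q')_v=\phi_j(q')$ for all $j$ and $v\in A_j'$.
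\end{lemma}
\begin{proof}
There are finitely many choices for the $A_j'$. For each, the inequalities define a polyhedron $Z_\delta$. The set of $\delta$ with $Z_\delta\neq\emptyset$ is a projection of a polyhedron, hence closed. So for small $\delta$, if $Z_\delta$ is non-empty then so is $Z_0$. Hoffman's bound \cite{Ho} then places $Z_\delta$ within $C\delta$ of $Z_0$.
\end{proof}

\subsection{Branes and Correspondences}
We identify $X$ with $Q\times\RR^n/\ZZ^n$, with coordinates $(q,p)$ and $\omega=dq\wedge dp$. The fibers of $\pi$ are the tori $F_q$, and $\sigma_0=\{p=0\}$ is the zero section.

\begin{definition}
A proper Lagrangian immersion $K\to X$ has \emph{finite type} if, for each ball $B\subset Q$, the translates of $K$ by $\ZZ^n\subset Q$ have only finitely many different restrictions to $\pi^{-1}(B)$. A \emph{brane} is a graded spin Lagrangian of finite type, with at worst transverse double points, carrying a rank one local system with holonomy in $U_\Lambda$.
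\end{definition}

A torus Hamiltonian isotopic to $F_q$ carries the \emph{tautological} local system over $\cO_q$, with holonomy $T^{-v\cdot q}z^v$ along $v\in\ZZ^n=H_1(F_q)$. Specializing $z$ gives $F_z$. As usual, the sign of the identification with $\ZZ^n$ is chosen so that moving $q$ to $q'$ changes areas by $v\cdot(q'-q)$.

Let $X'$ be a second space of the same kind, and let $P\subset X'$ and $\Gamma\subset\overline{X'}\times X$ be graded spin Lagrangians with local systems. If the fiber product $P\times_{X'}\Gamma$ is transverse, it immerses into $X$ as a Lagrangian, and inherits a grading, a spin structure and a local system; see \cite{F2}.

\section{Construction of Tropical Lagrangians in $X$}
\label{sec:construction}
\subsection{The Pair of Pants}
Let $A$ be a finite set with $|A|\geq2$, and let $X_A=\RR^A\times\RR^A/\ZZ^A$ have coordinates $(w,\theta)$. Let $V_A\subset\RR^A$ be the locus where $\min_v w_v$ is attained at least twice. Fix $\delta>0$. Take independent random variables $\eta_v$ with a common smooth even density, positive exactly on $(-\delta,\delta)$, and set
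\[
\mu(w)=\mathbb E\big[\min_v(w_v+\eta_v)\big],\qquad g(w)=\min_vw_v-\mu(w)\geq0 .
\]
The function $\mu$ is smooth, and $\partial_v\mu$ is the probability that $v$ attains the minimum. It is positive exactly when $w_v<\min w+2\delta$; we then call $v$ \emph{active}. If $g(w)>0$, at least two indices are active. On $V_A$ we have $g\geq g_0:=\mathbb E[\max(\eta_u,\eta_v)]>0$, where $u\ne v$. On the chamber where $w_v$ is smallest,
\begin{equation}\label{eq:dg}
dg=e_v-\sum_u(\partial_u\mu)\,e_u .
\end{equation}
In particular $dg$ is smooth modulo $\ZZ^A$ on all of $\RR^A$.

Fix $0<t_0<g_0$. Choose a smooth curve $S\subset(0,\infty)\times[0,1]$, with coordinates $(t,\rho)$, consisting of the rays $[t_0,\infty)\times\{0,1\}$ and an arc $t=\tau(\rho)<t_0$, $0<\rho<1$. We require $\tau$ to have a single critical point $\rho_0$, a non-degenerate minimum. Put
\[
P_A=\{(w,\rho\,dg(w))\;:\;(g(w),\rho)\in S\}\subset X_A .
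\]
Near $V_A$ we have $\rho\in\{0,1\}$, so the formula makes sense there. This is the surgery of two sections from \cite[\S3]{H1}, applied to the tropical hyperplane.

\begin{lemma}\label{lemma:pants}
$P_A$ is an embedded, exact, graded, spin Lagrangian of finite type.
\end{lemma}
\begin{proof}
Where $g>0$, the $v$-th component of \eqref{eq:dg} lies in $(0,1)$. Hence the pairs $(w,\rho)$ form a smooth two-sided hypersurface in $\RR^A\times\RR$, which embeds in $X_A$. It is stably parallelizable, so spin. It is Lagrangian because $\theta\,dw=\rho\,dg$ is locally pulled back from the curve $S$. Finite type holds because $P_A$ is invariant under translation by $(1,\dots,1)$, and $\mu$ is locally independent of coordinates exceeding $\min w+2\delta$.

A primitive of $w\,d\theta$ over each chamber is $\rho\,w\cdot dg-\int\rho\,dt$, where the integral runs along $S$ from the lower ray to $(g,\rho)$. It vanishes on the sheet $\rho=0$. On the sheet $\rho=1$ it equals $\mu-w\cdot d\mu$ plus a constant independent of the chamber. So it is globally smooth. It depends only on $\rho$ and on differences of active coordinates, and so is bounded with bounded derivatives.

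The projection to $\RR^A$ is singular only along $\rho=\rho_0$. Near this locus $P_A$ has the generating function $\rho g(w)-\int\tau\,d\rho$. Its Morse index in $\rho$ is $0$ for $\rho<\rho_0$ and $1$ for $\rho>\rho_0$. The indicator function of $\{\rho>\rho_0\}$ is therefore a global Maslov potential.
\end{proof}

\subsection{Tropical Lagrangians as Compositions}
Given $\ff$, put $X'=\prod_jX_{A_j}$, $P=\prod_jP_{A_j}$ and $\iota=(\iota_1,\dots,\iota_k)$. Let $D$ be the linear part of $\iota$, an integer matrix, and define
\[
\Gamma=\{((\iota(q),\theta),(q,D^{\mathsf T}\theta))\}\subset\overline{X'}\times X .
\]
Correspondences of this kind are studied in \cite{HH}. The inclusion of $\Gamma$ is injective on $\pi_1$, so $\Gamma$ bounds no non-constant holomorphic disks. For a function $H$ on $X'\times X$ invariant under integer translations of the base, let $\Gamma_H$ be the image of $\Gamma$ under its time one flow.

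\begin{definition}
The \emph{tropical Lagrangian} of $\ff$ is $L(\ff)=P\times_{X'}\Gamma_H$. We take $H=0$ if $\ff$ is a primitive complete intersection, and $H$ small and generic otherwise.
\end{definition}

\begin{theorem}\label{thm:construction}
Let $\epsilon>0$. For small $\delta$ and $H$ the fiber product is transverse, and $L(\ff)$ has the following properties.
\begin{itemize}
\item \textbf{Admissibility:} It has finite type and only transverse double points.
\item \textbf{Valuation projection:} $\pi(L(\ff))$ lies within $\epsilon$ of $Z(\ff)$.
\item \textbf{Topology:} It is embedded if $\ff$ is a primitive complete intersection.
\end{itemize}
\end{theorem}
\begin{proof}
At a point of $\pi(L(\ff))$ each $\phi_j$ has two terms within $3\delta$ of the minimum, provided $H$ is small. Lemma \ref{lemma:hoffman} gives the second property. The correspondence $\Gamma_H$ is invariant under the translations $(Dm,m)$, $m\in\ZZ^n$. The part of $L(\ff)$ over a ball centered at $m$ is therefore determined by the part of $P$ over a ball centered at $Dm$. This gives finite type.

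The quotient of $\Gamma$ by these translations is embedded in the compact torus on which $H$ is defined. Two distinct points of $\Gamma_H$ with the same $X$-component have distinct images in that torus. By varying $H$ we can therefore move any one, two or three such points independently in all directions. By the Sard--Smale theorem, for generic $H$ the fiber product and its double points are transverse, and there are no triple points.

Now let $\ff$ be a primitive complete intersection and $H=0$. With $g_j=g\circ\iota_j$,
\begin{equation}\label{eq:L}
L(\ff)=\Big\{\Big(q,\sum_j\rho_j\,dg_j(q)\Big)\;:\;(g_j(q),\rho_j)\in S\text{ for all }j\Big\}.
\end{equation}
Fix $q\in\pi(L(\ff))$. By Lemma \ref{lemma:hoffman} there is $q'\in Z(\ff)$ such that the active exponents of each $f_j$ are vertices of $\Delta_j(q')$. By \eqref{eq:dg}, $dg_j=v_j-\bar v_j$. Here $v_j$ is one of these vertices, and $\bar v_j$ is an average with positive weights of $v_j$ and at least one other vertex. Hence for $0<s\le1$ the point $v_j-s\,dg_j$ lies in $\Delta_j(q')$ and is not a vertex. So $s\,dg_j$ lies in $M_j(q')\otimes\RR$ and is not integral.

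In particular the $dg_j$ are linearly independent. The image of $TP_{A_j}$ in $\RR^{A_j}$ is either everything or $\ker dg$, so this is the required transversality. If two parameters $\rho,\rho'$ give the same point, then $\sum_j(\rho_j-\rho'_j)dg_j\in\ZZ^n$. Since the sum of the $M_j(q')$ is direct and saturated, each term is integral. Thus $\rho=\rho'$.
\end{proof}

\begin{remark}
For $k=1$, formula \eqref{eq:L} is the surgery $\sigma_0\#\sigma_{-\phi}$ defining $L(\phi)$ in \cite{H1}, formed with the smoothing $\mu\circ\iota$ of $\phi$. For general $k$ it is the fiberwise sum \cite{Su} of the $L(\phi_j)$.
\end{remark}

\section{Unobstructedness of Tropical Lagrangians}
\label{sec:unobstructed}
\subsection{De Rham Model for Lagrangian Floer Theory}
\label{subsec:model}
For $b\in CF^1(L)$ of positive valuation, $\mathfrak m^b_j$ denotes the operation obtained from the $\mathfrak m_i$ by inserting $b$ in all possible ways. We call $b$ a \emph{bounding cochain} if $\mathfrak m_0^b=0$. We use complex coefficients and weight curves by area and holonomy.

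\subsubsection*{Existing Constructions}
Part (a) below is due to Fukaya--Oh--Ohta--Ono and Akaho--Joyce \cite{FOOO1,AJ}; for the de Rham version see \cite{FOOO2,AFOOO} and \cite[\S3]{F2}. Part (b) is from \cite[\S\S5--7]{F2}, which builds on \cite{LL}.

\begin{theorem}\label{thm:closed}
For closed branes in closed symplectic manifolds the following hold.
\begin{enumerate}
\item[(a)] A finite set of pairwise transverse branes forms a curved, unital, gapped filtered $A_\infty$ category, well defined up to pseudo-isotopy. The space $\CF(K,K')$ consists of differential forms on $K\times_XK'$ with Novikov coefficients. For embedded $K$, the area zero part of $\CF(K)$ is the de Rham algebra.
\item[(b)] Suppose that $P$ and $\Gamma$ have vanishing curvature, and that $L=P\times_{X'}\Gamma$ is transverse and belongs to this set. The spaces $\cM(K)$ of forms on $P\times_{X'}\Gamma\times_XK$ form a right module, whose operations $\mathfrak n_j$ count quilted strips. The function $\one$ on the diagonal component of $L\times_XL$ satisfies
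\[
\mathfrak n_0(\one)\equiv0,\qquad \mathfrak n_1(\one;x)\equiv\pm x\pmod{\Lambda_+}\quad\text{for }x\in\CF(L,K).
\]
\end{enumerate}
\end{theorem}

\subsubsection*{Non-compact Branes}
We give $X$ and $X'$ their translation invariant complex structures, and impose no growth condition on forms.

\begin{prop}\label{prop:model}
Theorem \ref{thm:closed} holds for branes of finite type in $X$, $X'$ and $\overline{X'}\times X$, when $\Gamma\to X$ is proper.
\end{prop}
\begin{proof}
The construction in \cite{FOOO2,F2} has four steps:
\begin{enumerate}
\item[(1)] Kuranishi structures are built from a locally finite choice of obstruction spaces.
\item[(2)] Below a cut level, perturbations are chosen by induction over boundary strata.
\item[(3)] Stokes' formula gives the relations, and pseudo-isotopies between choices, modulo that level.
\item[(4)] A homotopy limit removes the cut level.
\end{enumerate}
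Step (1) is local on the moduli spaces. The other steps use closedness of the branes to ensure that the curves below a cut level form compact sets, which are closed under passing to the factors of a broken curve. We give a cut function with these properties.

Finite type bounds the local geometry of the branes and of their intersections uniformly. The monotonicity lemma \cite{Si} then gives $\diam(u)\le C(1+\omega(u))$ for every holomorphic polygon $u$, and for every quilted strip after folding. So the curves of area at most $E$ can be translated into one of finitely many compact configurations. By Gromov compactness their areas form a finite set. This gives gappedness, and also $\diam(u)\le C\omega(u)$ after enlarging $C$.

Choose a proper $1$-Lipschitz function $\varrho\geq0$ on $X$ which is constant near each transverse intersection point. For a curve with output $ev_0(u)$, put
\[
s(u)=\varrho(ev_0(u))+2C\omega(u).
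\]
For a fixed number of marked points, $\{s\le R\}$ is compact. Suppose that $u$ breaks into $u'$, carrying the output, and $u''$. Then $s(u')\le s(u)$ and
\[
s(u'')\le\varrho(ev_0(u))+C\omega(u')+2C\omega(u'')\le s(u).
\]
We can therefore perform steps (2) and (3) near $\{s\le R\}$; perturbations relative to a compact subset are part of the theory in \cite{FOOO2}. The spare factor $2$ leaves room for the Kuranishi charts, and the choice of $\varrho$ takes care of constant polygons. We obtain operations and pseudo-isotopies modulo
\[
I_R=\Big\{\sum T^\lambda x_\lambda\;:\;x_\lambda=0\text{ on }\{\varrho<R-2C\lambda\}\Big\},
\]
which is an ideal by the diameter bound.

For step (4), take structures modulo $I_R$ and $I_{R+1}$, and a pseudo-isotopy between them modulo $I_R$. Extend its generator by multiplying the outputs by cut-off functions. Then integrate the differential equation of a pseudo-isotopy, starting from the second structure. This promotes the first structure to one modulo $I_{R+1}$, as in the closed case. Each coefficient stabilizes on each compact set as $R\to\infty$. The congruences in (b) involve only constant curves, and are unchanged.
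\end{proof}

We record three features of the construction.
\begin{itemize}
\item \emph{Extension.} Structures already chosen on subcollections can be kept when further branes are added, by transport along a pseudo-isotopy.
\item \emph{Locality.} Operations and pseudo-isotopies are built from integrals over small neighborhoods of holomorphic polygons. So diameter bounds for broken polygons bound their range and the classes which weight them. If two branes agree on a region containing all the relevant polygons of area at most $E$, the corresponding terms agree up to pseudo-isotopy.
\item \emph{The classical case.} For embedded branes on whose relative $\pi_2$ the form $\omega$ vanishes, generic almost complex structures suffice and we recover Floer's theory. There we use the K\"unneth formula. We also use invariance under uniformly tame changes of almost complex structure, and under Hamiltonians with bounded derivatives.
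\end{itemize}

\subsection{Proof of Unobstructedness}
Give $P$ the trivial local system and $\Gamma_H$ any unitary local system $\xi$. Give $L(\ff)$ the induced brane structure.

\begin{prop}\label{prop:unobstructed}
$L(\ff)$ has a bounding cochain $b$. For every torus $F$ which is Hamiltonian isotopic to a fiber $F_q$ and is in general position with respect to $L(\ff)$, there is an isomorphism of complexes
\[
\CF((L(\ff),b),F;\cO_q)\cong\cM(F).
\]
\end{prop}
\begin{proof}
Neither $P$ nor $\Gamma_H$ bounds a non-constant disk, so their curvatures vanish. By Theorem \ref{thm:construction} and Proposition \ref{prop:model}, the module $\cM$ and the element $\one$ exist. Apply Lemma \ref{lemma:cyclic}. The cochain $b$ is defined from $\cM(L(\ff))$ alone, so it is the same for every $F$.
\end{proof}

\section{Mirror Symmetry for $L(\ff)$}
\label{sec:mirror}
\subsection{The Pair of Pants is Mirror to a Hyperplane}
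Let $x_v$, $v\in A$, be the coordinates on the torus mirror to $X_A$. For pants of dimension two, compare the computation in \cite[\S2]{H2}.

\begin{prop}\label{prop:hyperplane}
There are signs $\varepsilon_v$ such that, for every $w\in\RR^A$, the complex $\CF(P_A,F_w;\cO_w)$ is homotopy equivalent to
\[
\cO_w\xrightarrow{\ \sum_v\varepsilon_vx_v\ }\cO_w .
\]
\end{prop}
\begin{proof}
The fiber $F_0$ meets $P_A$ transversely in two points of adjacent degrees, which we normalize to be $0$ and $1$. Both Lagrangians are exact, so there are finitely many rigid strips, all of the same area. Up to a power of $T$, the differential is a Laurent polynomial $G\in\ZZ[x^{\pm1}]$.

We claim that $G$ computes the complex for every $w$. For small $w$ we use Fukaya's trick \cite{F1}. Choose a compactly supported diffeomorphism, $C^1$-close to the identity, which preserves $P_A$ and takes $F_0$ to $F_w$. It carries the almost complex structure to a tame one and identifies the strips. Up to rescaling the two generators, the change in their areas is cancelled by the change in the tautological local system.

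For general $w$, the map $s_t(w,\theta)=(tw,\theta)$ multiplies areas by $t$. By Lemma \ref{lemma:pants} and its proof, the isotopy $s_t(P_A)$ is generated by a Hamiltonian with bounded derivatives. So the complex at $tw$ is obtained from the complex at $w$ by the substitution $T\mapsto T^t$. This substitution fixes $G$, which proves the claim.

It remains to find $G$. If $w\notin V_A$, then $F_{tw}$ is disjoint from $P_A$ for large $t$. So $G$ is a unit of $\cO_{tw}$, meaning that exactly one of its monomials has least $w$-weight. Let $m_v$ be the exponent of this monomial on the chamber where $w_v$ is smallest. Continuity of the least weight across a wall gives $m_u-m_v=d_{uv}(e_u-e_v)$. Summing over three indices shows that all $d_{uv}$ equal one integer $d\geq0$. Thus, up to a monomial factor, $G$ is a homogeneous polynomial of degree $d$ containing every $x_v^d$.

Now take $w_u=w_v=0$ and all other coordinates large. On a large neighborhood of $F_w$, the Lagrangian $P_A$ is the product of zero sections with an embedded exact circle in a cylinder. This circle meets the fiber twice and bounds two bigons with it. They have equal areas, and their boundary classes differ by $e_u-e_v$. By monotonicity, all other strips have larger area. The ideal generated by the differential is a homotopy invariant. So the initial form of $G$ at $w$ is $x_u\pm x_v$, up to a unit of $\CC[x^{\pm1}]$. Hence $d=1$, and the coefficients of $G$ agree up to sign.
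\end{proof}

\subsection{Prescribing the Equations}
\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix $q_0\in Q$, and let $F$ be a generic Hamiltonian perturbation of $F_{q_0}$. By Proposition \ref{prop:unobstructed} it suffices to compute $\cM(F)$. After folding, this is the classical Floer complex of the pair $(\Gamma_H,P\times F)$. These two Lagrangians are far apart outside a compact set. By Hamiltonian invariance we may replace them by $(\Gamma,P\times F_{q_0})$.

The symplectomorphism
\[
(w,\theta,q,p)\longmapsto(w-D(q-q_0),\ \theta,\ q,\ p-D^{\mathsf T}\theta)
\]
of $\overline{X'}\times X$ preserves $P\times F_{q_0}$ and takes $\Gamma$ to $F_{\iota(q_0)}\times\sigma_0$. The tautological local system is pulled back from the old coordinate $p$, which is $p+D^{\mathsf T}\theta$ in the new coordinates. The factor pulled back from $D^{\mathsf T}\theta$ is defined on the whole ambient space, so we may transfer it to the other Lagrangian. Since $\sigma_0$ meets $F_{q_0}$ once, the K\"unneth formula gives
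\[
\cM(F)\simeq\bigotimes_j\CF(P_{A_j},F_{\iota_j(q_0)}).
\]
Here the $j$-th fiber has holonomies $\xi_{jv}T^{-v\cdot q_0}z^v$, where the $\xi_{jv}\in U_\Lambda$ are the holonomies of $\xi$ around suitably oriented coordinate circles. In other words, it is obtained from the tautological system by the substitution $x_v=\xi_{jv}T^{\val c_{jv}}z^v$. Choose
\[
\xi_{jv}=\varepsilon_v\,c_{jv}\,T^{-\val c_{jv}},
\]
which does not depend on $q_0$. By Proposition \ref{prop:hyperplane} the $j$-th factor is then $\cO_{q_0}\xrightarrow{f_j}\cO_{q_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\ff$ be a tropical basis for $Y$. For a primitive complete intersection, take the given equations. Put $L=L(\ff)$. The Koszul complex at $z$ has non-zero cohomology exactly when $\ff(z)=0$, so the support is $Y$. It follows that $L$ meets $F_q$ for every $q\in\Trop Y$. Theorem \ref{thm:construction} gives the remaining statements.
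\end{proof}

\begin{example}\label{exam:immersed}
Let $Y=\{1,2\}\subset\Lambda^*$. An embedded graded Lagrangian over a bounded interval is a disjoint union of essential circles. Each circle is Hamiltonian isotopic to a fiber, and disjoint circles give different fibers. With rank one local systems, the support contains at most one point of each valuation. So no embedded brane satisfies Theorem \ref{thm:A} for this $Y$.
\end{example}

\section{Unobstructedness and Realizability of Tropical Curves}
\label{sec:curves}
\subsection{Lifts and Realizations}
A \emph{smooth tropical curve} is a connected trivalent graph $V\subset Q$ with finitely many straight edges, some unbounded, and at least one vertex. We require that in suitable integral coordinates centered at each vertex $v$, the edges point along $e_1$, $e_2$ and $-e_1-e_2$. Let $V_v$ be the union of these three rays, and put $k=n-1$.

A \emph{model} at $v$ is a curve $Y_v$ given, in the corresponding coordinates, by $k$ equations
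\begin{equation}\label{eq:model}
1+\alpha_1z_1+\alpha_2z_2=0,\qquad1+\alpha_jz_j=0\quad(3\le j\le n),\qquad\alpha_j\in U_\Lambda .
\end{equation}
A \emph{realization} of $V$ is a closed analytic curve $Y\subset(\Lambda^*)^n$ with tropicalization $V$, whose initial degenerations at each vertex and along the adjacent open edges are those of a model. For reduced curves this is the usual requirement that all edges have multiplicity one; compare \cite{BPR}.

For $|A|=3$, the Lagrangian $P_A$ is the product of a line with an exact pair of pants. Each end of the latter is the product of a ray with an exact circle. Straighten these circles by an exact isotopy, and multiply by a torus fiber in the remaining $n-2$ directions. We obtain a Lagrangian $L_v$ over a neighborhood of $V_v$, exact for the primitive centered at $v$. Outside a compact set it is the union of the periodized conormal bundles $e\times T^k$ of the three rays. By the K\"unneth formula,
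\begin{equation}\label{eq:topology}
H^1(L_v)=H^1(T^n),\qquad H^2(L_v)\hookrightarrow\bigoplus_{e}H^2(e\times T^k).
\end{equation}

For large $\ell$, place a copy of $L_v$ at each vertex of $\ell V$ and glue along the conormal bundles. Call the result $L^\ell$. Rescaling $Q$ by $1/\ell$ turns it into the \emph{standard lift} $L_V$ of \cite{Ma,Mi}, and multiplies all areas by $1/\ell$. We grade each $L_v$ so that its Floer cohomology with fibers lies in degrees $0,\dots,k$. This condition fixes the grading on each conormal bundle, so $L^\ell$ is graded.

\begin{theorem}\label{thm:curves}
Suppose that $L^\ell$ is spin. For all sufficiently large $\ell$, it carries a unitary local system with a bounding cochain if and only if $V$ has a realization.
\end{theorem}

To construct a bounding cochain from a realization $Y$, we solve two equations together. One is the Maurer--Cartan equation. The other says that Floer cohomology with fibers is non-zero along $Y$. Keeping the second equation satisfied to a given order forces the next obstruction to the first to vanish.

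From now on we write $V$ and $L$ for $\ell V$ and $L^\ell$. The substitution $T\mapsto T^\ell$ matches the realizations of the two curves. We use the following notation.
\begin{itemize}
\item $x=O(\lambda)$ means $\val x\geq\lambda-C$, with $C$ independent of $\ell$, of $\lambda$ and of the position along $V$. \emph{Bounded} means $O(0)$. A \emph{bounded unit} also has bounded inverse.
\item $\gamma=c\ell$, where $c>0$ is sufficiently small in terms of the unscaled data.
\item $S_v(s)$ is the union of the unbounded edges at $v$ with the initial fraction $s$ of each bounded edge at $v$.
\end{itemize}

\subsection{Some Tools}
\subsubsection*{Floer Complexes over Polytopes}
We use affinoid coefficients as in Abouzaid's family Floer theory \cite{Ab}. Lemma \ref{lemma:diameter} takes the place of the reverse isoperimetric inequality \cite{GS}.

Let $h$ be a generic small perturbation of $\sum_j\cos2\pi p_j$, and put $F_q^\pm=\{(q\pm dh(p),p)\}$. By transversality in one-parameter families, $F^\pm_q\cap L_v$ is finite for all $q\in V_v$. It is transverse except at finitely many $q\neq v$.

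\begin{lemma}\label{lemma:diameter}
There are $C,r_0>0$, independent of $\ell$, with the following property. Let $q,q'$ lie within $r_0$ of a common point of $V$. Then every possibly broken holomorphic polygon $u$ with boundary on $L\cup F_q^+\cup F^-_{q'}$ lifts to the universal cover of $X$ with diameter at most $C(1+\omega(u))$. The same holds for $(V_v,L_v)$.
\end{lemma}
\begin{proof}
For $q=q'\in V$ the three Lagrangians meet pairwise in finitely many points. Enclose these in small disjoint balls. Outside the concentric balls of half the radius, the Lagrangians are a positive distance apart. This persists for nearby $q,q'$. Up to translation, the configurations near $F_q$ form a compact family independent of $\ell$, so these choices can be made uniformly.

A lifted curve of diameter $R$ passes through at least $R/C-1$ points which lie outside the lifted balls and are at mutual distance at least $1$. Monotonicity gives a definite amount of area near each of them.
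\end{proof}

A disk on $L$ whose diameter is a small multiple of $\ell$ has boundary on a single $L_v$, and is therefore constant. So non-constant disks on $L$ have area at least $\gamma$.

Let $\Pi$ be a polytope containing $q$ and $q'$, of diameter at most a small constant $r$. By Lemma \ref{lemma:diameter}, a polygon of area $E$, weighted by the tautological local systems, contributes $O(E/2)$ in $\cO(\Pi)$. Operations and pseudo-isotopies are therefore defined over $\cO(\Pi)$, and are bounded. Geometry and inputs at a distance from $q$ comparable to $\ell$ enter only with a factor $O(\gamma)$.

\begin{lemma}\label{lemma:continuation}
If $r$ is small, then over $\cO(\Pi)$ there are bounded closed morphisms of degree zero between $F_q^+$ and $F_{q'}^-$ which are inverse to each other in cohomology.
\end{lemma}
\begin{proof}
If $q=q'$, the tori are Hamiltonian isotopic and exact for a common primitive. Their Floer complex has $2^n$ generators, so its differential vanishes. The generators of degree zero are then inverse up to a monomial. For $q'$ near $q$, Fukaya's trick shows that the counts are unchanged, up to rescaling the generators.
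\end{proof}

Choose points $q_i$ along $V$, including the vertices. Choose tori $F_i=F^\pm_{q_i}$ transverse to $L$, with opposite signs at consecutive points. Choose polytopes $\Pi_i\ni q_i$ of diameter at most $r/2$ whose interiors cover $V$. We arrange that $\Pi_i\cap V$ is a tripod if $q_i$ is a vertex and a segment otherwise, and that only consecutive polytopes meet. We use a fixed, eventually periodic pattern on each $V_v$, adjusted in the middle of the bounded edges. Put
\[
R_i=\cO(\Pi_i),\qquad\cF_i=\CF(L,F_i;R_i),\qquad\cF_i^v=\CF(L_v,F_i;R_i).
\]
For $q_i\in S_v(0.9)$, locality identifies $\cF_i$ with $\cF_i^v$ by bounded maps, so that the module operations agree up to $O(\gamma)$. We write $x\cdot e$ for $\mathfrak m_2(x,e)$.

\subsubsection*{The Local Computation}
By Proposition \ref{prop:hyperplane} and the K\"unneth formula, $\CF(L_v,F_q;\cO_q)$ is the Koszul complex of the equations of a model $Y_v$. Changing the local system on $L_v$ translates the model. So, for a given spin structure, each model comes from exactly one unitary local system.

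Let $B_i$ be the ring of functions on $Y_v\cap\val^{-1}(\Pi_i)$. Let $N_i$ be its normal module. This is a quotient of $B_i^n$, where $a\in\Lambda^n$ stands for the vector field $\partial_a=\sum a_jz_j\partial/\partial z_j$. Over $\Pi_i$ we normalize each equation \eqref{eq:model} by dividing it by a monomial which dominates at $q_i$.

\begin{lemma}\label{lemma:local}
Let $q_i\in V_v$.
\begin{enumerate}
\item[(a)] $\cF_i^v$ is homotopy equivalent, through bounded maps and homotopies, to a free complex $K_i$ of rank $\binom kj$ in degree $j$. The entries of its last differential are the normalized equations of $Y_v$.
\item[(b)] The complex $H_i=K_i\otimes B_i$ has zero differential. The action of the forms $a\cdot dp$ induces isomorphisms $\bigwedge^jN_i\otimes H_i^0\to H_i^j$, which are bounded with bounded inverse.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:continuation}, $\cF^v_i\otimes\cO_q$ is equivalent to the Koszul complex for every $q\in\Pi_i$. The corresponding affinoid subdomains contain all points of $\val^{-1}(\Pi_i)$. So the only cohomology of $\cF_i^v$ is an invertible $B_i$-module in degree $k$. This module is free, since a connected affinoid subdomain of $\mathbb P^1$ has a principal ideal domain as its ring of functions. Hence $\cF_i^v$ is homotopy equivalent to the Koszul resolution of $B_i$.

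The form $a\cdot dp$ acts by weighting each strip with its integral along the boundary. This action is homotopic to $\pm\partial_ad$, and the homotopy class of $\partial_ad$ is preserved by homotopy equivalences. On the Koszul complex, $\partial_ad$ is the wedge product with the $\partial_a$-derivatives of the equations. These derivatives identify $N_i$ with $B_i^k$. This proves the lemma apart from the bounds.

The bounds are automatic for the finitely many $q_i$ within a fixed distance of $v$. They do not depend on the local system, since unitary translations are isometries of $R_i$. The same argument applies to the conormal bundle of a line, for which there are finitely many configurations up to translation.

For $q_i$ far along a ray, $\cF_i^v$ differs from the complex of that conormal bundle by terms whose valuation tends to infinity with $|q_i-v|$. Lemma \ref{lemma:perturbation} gives a bounded equivalence with a complex $K_i$ of the stated ranks. The entries of its last differential generate the ideal of $Y_v$, since they present the top cohomology. Both they and the normalized equations are close to the binomial equations of the ray. So the two lists differ by a bounded change of basis. The differential vanishes on $Y_v$ by comparison of ranks. Finally, the maps in (b) are small perturbations of those for the conormal bundle.
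\end{proof}

\subsection{Returning to the Proof}
\subsubsection*{Realizable Implies Unobstructed}
Let $Y$ be a realization, obtained by rescaling a fixed one. Choose its models $Y_v$ with $\alpha_j\in\CC^*$, and give each $L_v$ the corresponding local system. The holonomy on an end $e\times T^k$ is determined by the initial degeneration of $Y_v$ along $e$, which is the Floer support of that conormal bundle. For a bounded edge this is the same from both ends. So the local systems glue to one on $L$.

Over $S_v(0.9)$, the curve $Y$ is locally cut out by the normalized equations of $Y_v$ plus $O(\gamma)$. To see this, it suffices to find a positive gap before rescaling. On compact sets we lift the initial forms and use continuity of valuations. Over an unbounded edge, $Y$ is the graph of bounded functions with constant reduction on a punctured disk. They extend over the puncture, which gives a uniform gap.

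By Hensel's lemma we may identify $B_i$ with the ring of functions on $Y\cap\val^{-1}(\Pi_i)$. This changes the map $R_i\to B_i$ by $O(\gamma)$. Let $\cF_i|_Y=\cF_i\otimes B_i$, using the map given by $Y$. For $b\in CF^1(L)$ with $b=O(\gamma)$, let $d^b=\mathfrak m_1^b$ be the operator on $\cF_i|_Y$. Then
\[
d^b=d_v+O(\gamma),
\]
where $d_v$ is the differential coming from $L_v$ and $Y_v$. Lemma \ref{lemma:local} provides bounded chain maps $x\mapsto[x]\in H_i$ and $\jmath:H_i\to\cF_i|_Y$, and a bounded homotopy $\mathfrak h$, with
\begin{equation}\label{eq:contraction}
x=\jmath[x]+d_v\mathfrak hx+\mathfrak hd_vx .
\end{equation}

\begin{prop}\label{prop:step}
Let $\lambda\geq2\gamma$ and $\val b\geq\gamma$. Let $e_i\in\cF_i^0|_Y$ be bounded elements whose classes $[e_i]\in H_i^0=B_i$ are bounded units. Suppose that $\mathfrak m_0^b$ and all $d^be_i$ have valuation at least $\lambda$. Then $b$ and the $e_i$ can be changed by $O(\lambda)$ so that $\mathfrak m_0^b$ and all $d^be_i$ become $O(\lambda+\gamma)$.
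\end{prop}

If $q_i$ lies in two stars, the condition on $[e_i]$ holds for one if it holds for the other. This follows from \eqref{eq:contraction}, because the two differentials agree up to $O(\gamma)$.

\begin{proof}
Write $\equiv$ for equality up to $O(\lambda+\gamma)$. Terms quadratic in the corrections are $\equiv0$, and $[d^bx]\equiv0$ whenever $x=O(\lambda)$. Primitives of forms are taken one power of $T$ at a time, and so preserve valuations.

Let $\beta=O(\lambda)$ be a form which is closed on a region around $q_i$ of size comparable to $\ell$. Up to $\equiv$, the class $[\beta\cdot e_i]$ depends only on the cohomology class of $\beta$ on that region. It is computed by Lemma \ref{lemma:local}(b). Over the middle of an edge, $H^j(T^k;\Lambda)$ embeds isometrically in $\bigwedge^jN_i$. Therefore, over the middle of an edge,
\begin{equation}\label{eq:detect}
[\beta\cdot e_i]\equiv0\quad\Longrightarrow\quad\beta\equiv\text{an exact form}.
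\end{equation}
For an unbounded edge, the middle means a segment at distance comparable to $\ell$ from the vertex.

\emph{Step 1: local solutions.} The $A_\infty$ relations give $\mathfrak m_1^b(\mathfrak m_0^b)=0$, so $d\,\mathfrak m_0^b\equiv0$. They also give $d^bd^be_i=\pm\mathfrak m_2^b(\mathfrak m_0^b,e_i)$, so $[\mathfrak m_0^b\cdot e_i]\equiv0$. By \eqref{eq:detect} and \eqref{eq:topology}, $\mathfrak m_0^b$ is $\equiv$ an exact form over each star. We can therefore choose a $1$-form $\eta_v=O(\lambda)$ on $L$ such that $b_v=b+\eta_v$ satisfies $\mathfrak m_0^{b_v}\equiv0$ over $S_v(0.9)$. Elsewhere $\mathfrak m_0^{b_v}=O(\lambda)$.

\emph{Step 2: the error is a normal vector field.} Fix $v$, write $d'=d^{b_v}$, and consider the points $q_i\in S_v(0.8)$. Define $\nu_i\in N_i$ by
\[
[d'e_i]=\nu_i\cdot[e_i].
\]
Then $\nu_i=O(\lambda)$. We claim that $\nu_i\equiv\nu_j$ over $\Pi_i\cap\Pi_j$.

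Let $t:\cF_i|_Y\to\cF_j|_Y$ be the $b_v$-deformed product with the morphism of Lemma \ref{lemma:continuation}, with the usual sign. The operators $d'd'$ and $td'-d't$ are given by inserting $\mathfrak m_0^{b_v}$. By locality both are $\equiv0$. Up to $O(\gamma)$, the map $t$ is a bounded homotopy equivalence, and it commutes up to homotopy with the action of closed forms.

The element $y=te_i$ is bounded, $d'y=O(\lambda)$, and $[y]$ is a bounded unit. We show that
\begin{equation}\label{eq:compare}
te_i=\zeta e_j+d'x+O(\lambda)
\end{equation}
for a bounded unit $\zeta$ and a bounded $x$. Put $\zeta_1=[y]/[e_j]$, and replace $y$ by
\[
y-\zeta_1e_j-d'\mathfrak h(y-\zeta_1e_j).
\]
By \eqref{eq:contraction}, the new element has valuation at least $\min(\lambda,\val y+\gamma)-C$. Repeat this operation. At every stage the total subtracted has the form $\zeta e_j+d'x$, with $\zeta$ and $x$ uniformly bounded. So the bound $d'y=O(\lambda)$ does not deteriorate. After finitely many repetitions we reach \eqref{eq:compare}.

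Applying $d'$ to \eqref{eq:compare} gives $[td'e_i]\equiv\zeta\,\nu_j\cdot[e_j]$. On the other hand $d_vd'e_i\equiv0$, so \eqref{eq:contraction} gives $d'e_i\equiv\nu_i\cdot e_i+d_vx'$ with $x'=O(\lambda)$. Here $\nu_i$ is lifted to $B_i^n$. Hence
\[
[td'e_i]\equiv\nu_i\cdot[te_i]\equiv\zeta\,\nu_i\cdot[e_j].
\]
This proves the claim.

\emph{Step 3: removing the error on a star.} By Lemma \ref{lemma:liouville} there is $a\in\Lambda^n$, with $a=O(\lambda)$, such that $\nu_i\equiv a$ for $q_i\in S_v(0.7)$. Subtract the closed form $a\cdot dp$ from $\eta_v$. The conclusion of Step 1 still holds, and now $[d^{b_v}e_i]\equiv0$ for $q_i\in S_v(0.7)$.

\emph{Step 4: gluing.} Consider an edge joining $v$ and $w$. Over $S_v(0.9)\cap S_w(0.9)$ we have $d(\eta_v-\eta_w)\equiv0$. At the middle of the edge,
\[
[(\eta_v-\eta_w)\cdot e_i]\equiv[d^{b_v}e_i]-[d^{b_w}e_i]\equiv0 .
\]
Here we use that, by \eqref{eq:contraction}, each of $d^{b_v}e_i$ and $d^{b_w}e_i$ is $\equiv d^bx$ for some $x=O(\lambda)$. By \eqref{eq:detect}, $\eta_v-\eta_w\equiv d\chi$ for a function $\chi=O(\lambda)$. Cutting off $\chi$ along each edge, we obtain a global form $\eta=O(\lambda)$ such that $\eta-\eta_v$ is $\equiv$ an exact form over each $S_v(0.9)$.

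It follows that $\mathfrak m_0^{b+\eta}\equiv0$. Every $q_i$ lies in some $S_v(0.5)$, and there the element $s_i=d^{b+\eta}e_i$ satisfies $[s_i]\equiv0$ and $d_vs_i\equiv0$. By \eqref{eq:contraction}, $d^{b+\eta}(e_i-\mathfrak hs_i)\equiv0$.
\end{proof}

Start with $b=0$ and $e_i=\jmath(1)$. After decreasing $c$, these satisfy the hypotheses of Proposition \ref{prop:step} with $\lambda=2\gamma$. For large $\ell$, each application raises $\lambda$ by at least $\gamma/2$, and the corrections have valuation at least $\lambda-C\geq\gamma$. So the hypotheses persist with the same constants, and the cochains converge to a bounding cochain.

\subsubsection*{Unobstructed Implies Realizable}
As proposed in \cite{H2}, we take the Floer support. Let $b$ be a bounding cochain for some unitary local system. Modulo $T^\gamma$ the Maurer--Cartan equation reads $db=0$. So $b=b_0+O(\gamma)$, with $b_0$ closed and of positive valuation. In the classical module $\cF_i^v$, inserting $b_0$ multiplies each strip by the exponential of the integral of $b_0$ along its boundary. This is a change of unitary local system on $L_v$. Let $Y_v$ be the resulting model.

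For $q_i\in S_v(0.8)$, the complex $(\cF_i,\mathfrak m_1^b)$ is thus an $O(\gamma)$ perturbation of the complex in Lemma \ref{lemma:local}. By Lemma \ref{lemma:perturbation} it is equivalent to $K_i$, with the differential changed by $O(\gamma)$. Its top cohomology is $R_i/J_i$, where $J_i$ is generated by the normalized equations of $Y_v$ plus $O(\gamma)$. By Lemma \ref{lemma:continuation} the ideals $J_i$ agree on overlaps. They define an analytic curve over $\bigcup_i\Pi_i$.

For large $\ell$ its equations have the same initial forms as those of $Y_v$ at every point of $\Pi_i$. So its tropicalization is $V$, and it has the required initial degenerations. Since $V$ lies in the interior of $\bigcup_i\Pi_i$, the curve is closed in $(\Lambda^*)^n$. This completes the proof of Theorem \ref{thm:curves}, and hence of Theorem \ref{thm:C}.\qed

\appendix
\section{Algebraic Lemmas}
\label{app}
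The first lemma is Fukaya's \cite[\S\S6--7]{F2}. We include the short proof.

\begin{lemma}\label{lemma:cyclic}
Let $\cM$ and $\one$ be as in Theorem \ref{thm:closed}(b). Then $L$ has a bounding cochain $b$, and $\CF((L,b),K)\cong\cM(K)$ as complexes for every $K$ with vanishing curvature.
\end{lemma}
\begin{proof}
The map $\mathfrak n_1(\one;\cdot)$ is invertible, and $\mathfrak n_0(\one)$ has positive valuation. So the equation $\sum_j\mathfrak n_j(\one;b,\dots,b)=0$ has a unique solution $b$ of positive valuation, found by successive approximation. The deformed map $\Phi=\mathfrak n_1^b(\one;\cdot)$ is still invertible. Since $\mathfrak n_0^b(\one)=0$, the first module relation reads $\Phi(\mathfrak m_0^b)=0$. Hence $\mathfrak m_0^b=0$. The second relation then says that $\Phi$ is a chain map, up to sign.
\end{proof}

The next statement is the perturbation lemma for homotopy equivalences; see \cite{Cr}. Its formulas are geometric series in the perturbation.

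\begin{lemma}\label{lemma:perturbation}
Let $(\cF,d)$ and $(K,d_K)$ be complete complexes which are homotopy equivalent through bounded maps and homotopies. Let $d'=d+O(\lambda)$ satisfy $d'd'=0$, with $\lambda$ sufficiently large. Then $(\cF,d')$ is homotopy equivalent to $(K,d_K+O(\lambda))$, through maps and homotopies which differ from the given ones by $O(\lambda)$.
\end{lemma}

The last lemma is an approximate form of Liouville's theorem. We use the notation of Section \ref{sec:curves}.

\begin{lemma}\label{lemma:liouville}
For $q_i\in S_v(0.8)$, let $\nu_i\in N_i$ be $O(\lambda)$. Suppose that $\nu_i-\nu_j=O(\lambda+\gamma)$ on overlaps. Then there is $a\in\Lambda^n$, with $a=O(\lambda)$, such that $\nu_i=a+O(\lambda+\gamma)$ for $q_i\in S_v(0.7)$.
\end{lemma}
\begin{proof}
Compactify $Y_v$ to $\mathbb P^1$. The normal bundle extends over $\Lambda_0$ as the quotient of $\cO^n$ by the logarithmic tangent bundle. This quotient is $\cO(1)\oplus\cO^{n-2}$, and its global sections are the constants $a\in\Lambda^n$.

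Each ray of $V_v$ corresponds to the residue disk of a puncture. Choose a coordinate $t$ of degree one which vanishes at that puncture, so that $\val t$ is the lattice distance from $v$. Choose global sections forming a frame over the disk, and expand $\nu_i=\sum_m\nu_{im}t^m$. Number the polytopes outward along the ray, with $\Pi_0$ at the vertex. At every distance $s$ in the overlap of $\Pi_i$ and $\Pi_{i+1}$,
\begin{equation}\label{eq:laurent}
\val(\nu_{im}-\nu_{i+1,m})+ms\geq\lambda+\gamma-C .
\end{equation}

Let $m<0$ and $q_i\in S_v(0.7)$, and let $s$ be the outer end of $\Pi_i$. Choose $j$ such that $\Pi_j$ contains the point at distance $s+\gamma$. Then $\val\nu_{jm}+ms\geq\lambda+\gamma-C$. Summing \eqref{eq:laurent} from $i$ to $j$, at the outer ends of the polytopes, gives the same bound for $\nu_{im}$. No loss accumulates, by the ultrametric inequality. So the polar part of $\nu_i$ is $O(\lambda+\gamma)$.

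The three polar parts of $\nu_0$ extend to sections over the central affinoid, with the same bound. Subtracting them from $\nu_0$ leaves a global section $a$. Thus $\nu_0=a+O(\lambda+\gamma)$. For $m\geq0$, sum \eqref{eq:laurent} from $0$ to $i$, now at the inner ends of the polytopes. This shows that the non-negative part of $\nu_i-a$ is also $O(\lambda+\gamma)$.
\end{proof}

\end{document}
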